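\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\m}{\mathsf m}
\newcommand{\ff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\ww}{\mathbf w}
\newcommand{\dd}{\mathbf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{im}

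\begin{document}
\title{A continuum of nonlinear Maslov indices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Givental's asymptotic nonlinear Maslov index is a monotone
quasimorphism on the universal cover of the contactomorphism group of
$\R P^{2n-1}$. We show that, unlike the linear Maslov index, it is not
unique. For $n\geq 12$ there is a continuum of linearly independent monotone
quasimorphisms with the same normalization and the same vanishing property.
The same holds for the quotients of the contact sphere by any nontrivial
finite group acting freely and unitarily, in all large dimensions. The new
indices come from the connective $K$-theory of generating functions. Their
differences descend to the contactomorphism group itself and are
$C^0$-continuous. In particular neither this group nor its $C^0$-closure is
uniformly perfect.
\end{abstract}

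\section{Introduction and results}

\subsection{Basics on contact space forms}

Let $V=\C^n$, with real scalar product $\langle\cdot,\cdot\rangle$, and let
$\Gamma\subset U(n)$ be a nontrivial finite group which acts freely on the
unit sphere. We equip $M=S^{2n-1}/\Gamma$ with the standard contact
structure. The basic example is $\Gamma=\{\pm1\}$ and $M=\R P^{2n-1}$. Write
$\cC$ for the identity component of the contactomorphism group of $M$, and
$\tC$ for its universal cover.

A contact Hamiltonian $H_t$, $t\in[0,1]$, will be regarded either as a
function on $M$ or as a $\Gamma$-invariant function on $V$ which is
homogeneous of degree two. Its flow $\dot z=\pi i\nabla H_t(z)$ defines an
element $\phi_H\in\tC$. Thus $\phi_1$ is the Reeb loop $\{e^{2\pi it}\}$. For
$\phi\in\tC$ we denote by $\Phi:V\to V$ the corresponding time-one map.

\subsection{Maslov quasimorphisms}

A real function $\m$ on a group is a \textit{homogeneous quasimorphism} if
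$\m(\phi\psi)-\m(\phi)-\m(\psi)$ is bounded and $\m(\phi^k)=k\,\m(\phi)$ for
$k\in\Z$. Such a function is additive on commuting elements.

\begin{definition}\label{maslov}
A \textit{Maslov quasimorphism} is a homogeneous quasimorphism
$\m:\tC\to\R$ with the following properties.

(Normalization) $\m(\phi_1)=1$.

(Monotonicity) If $H\leq H'$, then $\m(\phi_H)\leq\m(\phi_{H'})$.

(Vanishing) $\m(\phi_H)=0$ if all $H_t$ are supported in a compact subset of
$M$ which is displaced by an element of $\cC$.
\end{definition}

Up to a factor, Givental's asymptotic nonlinear Maslov index \cite{G} is a
Maslov quasimorphism for $\R P^{2n-1}$; see \cite{BS} and
\cite[Proposition 1.2]{BZ}. Ben Simon \cite{BS} proved that its pullback to
$\widetilde{Ham}(\C P^{n-1})$ has the Calabi property up to a constant
factor. By \cite[Section 1.3]{BZ}, so has the pullback of any Maslov
quasimorphism.

The linear prototype is rigid. The homogeneous quasimorphisms of
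$\widetilde{Sp}(2n,\R)$ are the multiples of the Maslov index \cite{BSS}, and
this index governs the large scale geometry of the partial order on that
group \cite{BSH}. We ask whether the nonlinear index has the same status in
$\tC$. To answer this we first isolate what Givental's construction needs
from topology.

Fix a subgroup $G\subset\Gamma$ of prime order $p$. Let $W$ be a finite
dimensional unitary representation of $G$ without nonzero fixed vectors. A
\textit{cone} in $W$ is an open subset $U\subset W\setminus0$ which is
invariant under $G$ and under positive dilations. We write $U\leq U'$ if there
is a continuous $G$-map $U\to U'$. The \textit{join} of two cones is
$$U*U'=(U\times W')\cup(W\times U')\subset W\oplus W'.$$
We write $\Sp_j$ for $W\setminus0$ when $\dim_\C W=j$.

\begin{definition}
An \textit{index} is a real function $\iota$ on cones which is monotone with
respect to $\leq$ and satisfies
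$$\iota(\varnothing)=0,\qquad \iota(U*\Sp_1)=\iota(U)+1,\qquad
\iota(U*U')\geq\iota(U)+\iota(U').$$
It is \textit{additive} if the last inequality is always an equality.
\end{definition}

\begin{theorem}\label{construction}
Every additive index $\nu$ gives rise to a Maslov quasimorphism
$\m_\nu:\tC\to\R$.
\end{theorem}

The definition of $\m_\nu$ and the proof are in Section 2.

\subsection{Non-uniqueness}

The main result of the paper is the following.

\begin{theorem}\label{main}
For every $\Gamma$ there is a number $n(\Gamma)$, depending only on the
abstract group, such that for $n\geq n(\Gamma)$ the group $\tC$ carries a
continuum of linearly independent Maslov quasimorphisms of the form $\m_\nu$.
For real projective spaces one can take $n(\Gamma)=12$.
\end{theorem}

It rests on an exact computation. Suppose that, as a representation of
$\Gamma$,
$$V=(\C^r\otimes E)\oplus V',\qquad d=\dim_\C E\geq1,$$
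where $\Gamma$ acts trivially on $\C^r$ and $G$ acts on $E$ by scalars. Write
$z=(A,z')$, where $A$ is an $r\times d$ matrix. Let $\lambda(z)$ be the largest
eigenvalue of $AA^*$, and put
$$\Sigma_c=\{z\in S^{2n-1}:\lambda(z)=c/n\}/\Gamma\subset M.$$

\begin{theorem}\label{formula}
Let $s\geq p-1$ be a real number, and let
\begin{equation}\label{cs}
c=c(s)=\max_{0\leq j<r}\left(d+j-s\cdot\ord_p\binom{d+j-1}{j}\right).
\end{equation}
Then there is an additive index $\nu$ such that every contact Hamiltonian
satisfies
\begin{equation}\label{heavy}
\min_{[0,1]\times\Sigma_c}H\ \leq\ \m_\nu(\phi_H)\ \leq\
\max_{[0,1]\times\Sigma_c}H .
\end{equation}
\end{theorem}

This is proved in Section 3. The sets $\Sigma_c$ are compact and pairwise
disjoint. Hence quasimorphisms which satisfy \eqref{heavy} for distinct values
of $c$ are linearly independent.

\begin{example}\label{RP}
Let $M=\R P^{2n-1}$ with $n\geq12$, and take $r=3$, $d=4$. The binomial
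coefficients are $1,4,10$, so $c(s)=\max(4,6-s)$. As $s$ runs over $[1,2]$,
the number $c(s)$ runs over $[4,5]$.
\end{example}

\begin{proof}[Proof of Theorem \ref{main}]
Example \ref{RP} settles the case $\Gamma=\{\pm1\}$. In general $\Gamma$ is a
Frobenius complement, and so has a nontrivial center \cite[V.8.18]{H}. Take
$G$ central. If $n$ is large, some irreducible representation occurs in $V$
with large multiplicity. Let $E$ consist of $p^2$ copies of it, and put
$m=\ord_pd\geq2$ and $r=p^{m-1}+1$. For $0<j<r$ the number
$$\binom{d+j-1}{j}=\frac dj\prod_{l=1}^{j-1}\frac{d+l}{l}$$
has $p$-adic order $m-\ord_pj\geq1$, with equality for $j=p^{m-1}\geq p$. So
$c(p-1)\geq d+1$, while $c(s)=d$ for large $s$. By continuity $c(s)$ takes
every value in $[d,d+1]$.
\end{proof}

\textbf{Remark.} We do not decide whether Givental's index is unique for
$2\leq n\leq11$. The indices $\nu$ are obtained from explicit $K$-theoretic
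indices by a Hahn--Banach argument, and we do not claim that they are
canonical.

\subsection{$C^0$-continuity and other consequences}

Let $\overline{\cC}$ be the closure of $\cC$ in the homeomorphism group of $M$,
with the $C^0$-topology.

\begin{theorem}\label{C0}
For any additive indices $\nu,\nu'$, the difference $\m_\nu-\m_{\nu'}$ descends
to $\cC$ and extends to a continuous homogeneous quasimorphism on
$\overline{\cC}$.
\end{theorem}

Following Eliashberg and Polterovich \cite{EP}, write $\phi\geq\psi$ if
$\phi\psi^{-1}$ is generated by a nonnegative Hamiltonian. For $\phi,\psi$
generated by positive Hamiltonians, the \textit{relative growth} is
$$\gamma(\phi,\psi)=\lim_{k\to\infty}\tfrac1k\min\{l:\phi^l\geq\psi^k\}.$$
The pseudo-distance $\log\max(\gamma(\phi,\psi),\gamma(\psi,\phi))$ defines a
metric space $Z(M)$, whose study is proposed in \cite[Section 1.7]{EP}. For
the circle it is a line.

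\begin{corollary}\label{consequences}
Let $n\geq n(\Gamma)$.

(a) The space of continuous homogeneous quasimorphisms on $\overline{\cC}$ is
infinite dimensional. Neither $\cC$ nor $\overline{\cC}$ is uniformly perfect,
and commutator length is an unbounded conjugation-invariant norm on $\cC$.

(b) The completion of $Z(M)$ contains an isometric copy of every separable
metric space.

(c) For every Maslov quasimorphism $\m$, for instance Givental's, there is
$\phi\in\tC$ with $\m(\phi)>0$ such that $\phi^k\geq\mathrm{id}$ fails for all
$k\geq1$.

(d) None of the pairwise disjoint sets $\Sigma_c$, $c\in[d,d+1]$, is
displaceable by a contact isotopy.
\end{corollary}

Theorem \ref{C0} and the corollary are proved in Section 4. Part (a) should be
compared with two facts. For the contact sphere of dimension at least three,
all conjugation-invariant norms on $\cC$ are bounded \cite{FPR}. The group
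$\mathrm{Diff}_0(M)$ is uniformly perfect \cite{Ts}. The question whether
$\cC$ is bounded for every closed contact manifold is recorded in
\cite[Section 1.3.1]{Ar}.

\subsection{Other nonlinear Maslov indices}

Givental's construction was extended to lens spaces by Granja, Karshon,
Pabiniak and Sandon \cite{GKPS}, and transferred to other prequantization
spaces by reduction in \cite{BZ,Z}. Cant, Kilgore and Zhang \cite{CKZ} give a
Floer-theoretic version of the integer valued index. These works use ordinary
cohomology with coefficients in $\Z/p$, which produces one index for a given
$G$. In the Hamiltonian setting, the dependence of spectral invariants on the
coefficients was studied in \cite{KS}, and $C^0$-continuous quasimorphisms
were obtained as differences in \cite{K,CHMSS}. The latter idea suggested
Theorem \ref{C0}.

Several of our tools are borrowed. The generating functions are those of
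Givental and Th\'eret \cite{T}, in a form close to \cite{A}, and the proof of
Theorem \ref{construction} follows the scheme of \cite{G,BS,GKPS}. Attaching
an ideal to a $G$-space goes back to Fadell and Husseini \cite{FH}. It is well
known that $K$-theory gives Borsuk--Ulam theorems which ordinary cohomology
misses \cite{St,Ma}. Varying a valuation on a ring with two variables is the
device behind the $\Upsilon$-invariant of knots \cite{OSS}. Lemma \ref{HB} is
a sandwich theorem in the style of \cite{F}, and Lemma \ref{loops} is a
variant of results of Bott \cite{Bo} and Mitchell \cite{Mi}.

\section{Preliminaries on indices and generating functions}

\subsection{Indices}

A $G$-map $g:U\to U'$ yields a $G$-map of pairs $(W,U)\to(W',U')$, equal to
$\mathrm{dist}(w,W\setminus U)\,g(w)/|g(w)|$ on $U$ and to zero elsewhere.
Hence the join respects $\leq$. Any two cones $\Sp_j$ with the same $j$ map to
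each other, by raising the coordinates to suitable powers. Every index
satisfies $0\leq\iota(U)\leq\dim_\C W$.

Let $F,F'$ be continuous invariant functions, homogeneous of degree two. Then
\begin{equation}\label{join}
\{F\oplus F'>0\}\hookrightarrow\{F>0\}*\{F'>0\}
\quad\text{is a $G$-homotopy equivalence.}
\end{equation}
Indeed, multiply $w$ by $1-t+t\max(F(w),0)$, and $w'$ by the analogous factor.
This homotopy preserves both sets and ends in the smaller one. It also works
with parameters.

If $W'\subset W$ is an invariant complex subspace of codimension $j$, then the
inclusions give
\begin{equation}\label{restrict}
U\cap W'\ \leq\ U\ \leq\ (U\cap W')*\Sp_j .
\end{equation}

For an index $\iota$ put
$\bar\iota(U)=\lim_l\iota(U^{*l})/l=\sup_l\iota(U^{*l})/l$. This is again an
index.

\begin{lemma}\label{HB}
For every index $\iota$ and every cone $U_0$ there is an additive index
$\nu\geq\iota$ with $\nu(U_0)=\bar\iota(U_0)$.
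\end{lemma}

\begin{proof}
For an index $\mu$ and a cone $B$ put
$$\mu_B(U)=\sup_{l\geq0}\big(\mu(U*B^{*l})-l\bar\mu(B)\big)\leq\dim_\C W.$$
Then $\mu_B$ is an index, $\mu_B\geq\mu$, and
$\mu_B(U*B)\leq\mu_B(U)+\bar\mu(B)$. Consider the set of indices
$\mu\geq\iota$ such that $\mu(U*U_0)\leq\mu(U)+\bar\iota(U_0)$ for all $U$. It
contains $\iota_{U_0}$. It is closed under $\mu\mapsto\bar\mu$, under
$\mu\mapsto\mu_B$, and under suprema of chains. By Zorn's lemma it has a
maximal element $\nu$, and then $\nu=\bar\nu=\nu_B$ for all $B$. Thus
$\nu(U*B)\leq\nu(U)+\nu(B)$, so $\nu$ is additive. Finally
$\bar\iota(U_0)\leq\bar\nu(U_0)=\nu(U_0)\leq\bar\iota(U_0)$.
\end{proof}

\subsection{Generating functions}

Let $\sigma$ be a symplectic map of $V$ which commutes with $\Gamma$ and with
positive dilations, and is smooth away from $0$. An \textit{elementary
generating function} of $\sigma$ is an invariant function $f$, homogeneous of
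degree two, such that $w\mapsto z=w-\frac i2\nabla f(w)$ is a bi-Lipschitz
homeomorphism and $\sigma(z)=w+\frac i2\nabla f(w)$. It exists if $\sigma$ is
$C^1$-close to the identity. We need two cases. For autonomous $H$, the
function of $\phi_{\epsilon H}$ is $\pi\epsilon H+O(\epsilon^2|w|^2)$. For a
Hermitian operator $\xi$ with $\|\xi\|<1/2$, the function of $e^{2\pi i\xi}$ is
$$f_\xi(w)=\langle\tan(\pi\xi)w,w\rangle.$$

A \textit{tuple} is a sequence $\ff=(f_1,\dots,f_N)$ of elementary generating
functions, with $N$ odd. Its \textit{product} is
$\Phi=\sigma_N\cdots\sigma_1$. On $V^N$ put
$$F_\ff(w)=\sum_jf_j(w_j)+2\sum_{j<l}(-1)^{j+l}\langle iw_j,w_l\rangle,
\qquad q(w)=w_1-w_2+\dots+w_N,$$
and let $U(\ff)$ be the cone $\{F_\ff>0\}$. With
$z_j=w_j-\frac i2\nabla f_j(w_j)$, differentiation gives
\begin{equation}\label{gradient}
\nabla_jF_\ff+\nabla_{j+1}F_\ff=2i\,(z_{j+1}-\sigma_jz_j),\qquad j\in\Z/N .
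\end{equation}
Since $N$ is odd, the critical points of $F_\ff$ correspond to the fixed points
of $\Phi$. The critical points along the fibers of $q$ are given by
$z_{j+1}=\sigma_jz_j$ for $j<N$. At such a point, with $z=z_1$,
\begin{equation}\label{fiber}
q=\tfrac12(z+\Phi z),\qquad \nabla_qF_\ff=i(z-\Phi z).
\end{equation}

For two tuples put $\ff\sharp\bg=(\ff,\bg,0)$. Let
$Q(u,u')=-2\langle iu,u'\rangle$. This is a nondegenerate Hermitian form on
$V^2$ whose positive space is isomorphic to $V$. Directly from the definition,
\begin{equation}\label{sharp}
F_{\ff\sharp\bg}(w,w',u)=F_\ff(w)+F_\bg(w')+Q\big(q(w)-u,\ q(w')-u\big).
\end{equation}
In particular, appending two zeros to $\ff$ turns $F_\ff$ into $F_\ff\oplus Q$,
after a complex linear change of variables which does not depend on $\ff$. The
same holds for two zeros placed in front.

\begin{lemma}\label{linear}
(a) Let $\bg$ be a tuple of Hermitian forms whose product is the identity.
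Then $q$ maps the kernel of $F_\bg$ isomorphically onto $V$. A complex linear
change of variables, continuous in $\bg$, turns $F_{\ff\sharp\bg}$ into
$F_\ff\oplus F_\bg|_{\ker q}\oplus Q$.

(b) Let $P$ be an orthogonal projection commuting with $\Gamma$, and let $\bg$
consist of $N\geq3$ copies of $f_{P/N}$. Then the positive space of $F_\bg$ is
$V^{(N-1)/2}\oplus\im P$.
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{fiber} and \eqref{sharp}. By \eqref{gradient}, the
form of the zero tuple has the eigenspaces $\{w_j=e^{2\pi ijl/N}z:z\in V\}$,
with eigenvalues $-\tan(\pi l/N)$, for $|l|\leq(N-1)/2$. To obtain $F_\bg$ one
adds $\tan(\pi/N)P$. This gives (b).
\end{proof}

\begin{lemma}\label{flow}
Let $\ff^\tau$, $\tau\in[0,1]$, be a smooth path of tuples. Let $H^\tau$ be the
Hamiltonian which generates the path of products $\Phi^\tau$. Suppose that
$$H^\tau(\Phi^\tau z)\geq-C\,|z|\,|\Phi^\tau z-z|$$
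for some constant $C$. Then $U(\ff^0)\leq U(\ff^1)$.
\end{lemma}

\begin{proof}
Let $H_j$ generate $\tau\mapsto\sigma_j^\tau$. Then
$H^\tau(\Phi^\tau z)=\sum_jH_j(\sigma_j\cdots\sigma_1z)$, and the
Hamilton--Jacobi equation reads $\partial_\tau f_j(w_j)=\pi H_j(\sigma_jz_j)$.
Write $F=F_{\ff^\tau}$. The maps $\sigma_j$ are Lipschitz. So by
\eqref{gradient} the distance from $\sigma_jz_j$ to
$\sigma_j\cdots\sigma_1z_1$ is $O(|\nabla F|)$, and so is the distance from
$\Phi^\tau z_1$ to $z_1$. Hence $\partial_\tau F\geq-C'|w||\nabla F|$.

On $\{F>0\}$ the gradient does not vanish, by homogeneity. There the field
$C'|w|\nabla F/|\nabla F|$ is equivariant and locally Lipschitz. Along its
trajectories $F$ does not decrease and $|w|$ grows at most exponentially. Its
flow therefore exists for $\tau\in[0,1]$ and gives the required map.
\end{proof}

\subsection{Proof of Theorem \ref{construction}}

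Cutting an isotopy into short pieces, we represent any $\phi\in\tC$ by a tuple
$\ff$. For an index $\iota$ put
$$\iota(\phi)=\iota(U(\ff))-n(N-1)/2 .$$
After appending zeros, two tuples representing $\phi$ are joined by a piecewise
smooth path of tuples with constant product: one slides the subdivision
points, and subdivides a homotopy between the isotopies. So $\iota(\phi)$ is
well defined, by \eqref{join} and by Lemma \ref{flow} with $H^\tau=0$.

On the subspace $u=q(w)$ the function \eqref{sharp} is $F_\ff\oplus F_\bg$. By
\eqref{join} and \eqref{restrict},
\begin{equation}\label{sandwich}
U(\ff)*U(\bg)\ \leq\ U(\ff\sharp\bg)\ \leq\ U(\ff)*U(\bg)*\Sp_n .
\end{equation}
For an additive index $\nu$ this says that
\begin{equation}\label{defect}
\nu(\phi)+\nu(\psi)-n\ \leq\ \nu(\psi\phi)\ \leq\ \nu(\phi)+\nu(\psi).
\end{equation}
Thus $\m_\nu(\phi):=\lim_k\nu(\phi^k)/(nk)$ is a homogeneous quasimorphism, and
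\begin{equation}\label{rate}
\frac{\nu(\phi^k)}{nk}-\frac1k\ \leq\ \m_\nu(\phi)\ \leq\
\frac{\nu(\phi^k)}{nk}\qquad(k\geq1).
\end{equation}

Lemma \ref{linear} gives $\nu(\phi_1^k)=nk$, which is the normalization. If
$H\leq H'$, then $\phi_H$ is joined to $\phi_{H'}$ by a path with nonnegative
Hamiltonian, and Lemma \ref{flow} gives monotonicity.

Finally let $\phi^\tau$ be generated by a Hamiltonian supported in a compact
set $X$, and let $\psi$ displace $X$. Consider the path $\psi\phi^\tau$. Its
Hamiltonian vanishes at $\Psi\Phi^\tau z$ unless $z$ lies over $X$, and for
such $z$ we have $|\Psi\Phi^\tau z-z|\geq\epsilon|z|$. So Lemma \ref{flow}
applies in both directions. Applying this to iterates, we get
$\nu(\psi\phi^k)=\nu(\psi)$ for all $k$. By \eqref{defect}, $\m_\nu(\phi)=0$.
\qed

\subsection{The $K$-theoretic indices}\label{ku}

Let $ku$ be connective complex $K$-theory, with $ku_*=\Z[\beta]$. Let $h_*$ be
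the multiplicative $G$-equivariant homology theory represented by
$F(EG_+,ku)$. On a finite pointed $G$-complex $X$ its reduced value is
$\pi_*((ku\wedge X)^{hG})$, and it is extended to all $G$-spaces by direct
limits. Fix a nontrivial character $\chi$ of $G$, with Euler class $x$. We use
the following standard facts \cite{BG,GM}.

\begin{itemize}
\item Complex $G$-bundles have natural multiplicative Thom isomorphisms. The
Euler classes of line bundles satisfy
$e(L\otimes L')=e(L)+e(L')+\beta e(L)e(L')$.
\item The coefficient ring is the graded ring
$$R=ku^*(BG)=\Z[\beta][[x]]\big/\big(((1+\beta x)^p-1)/\beta\big).$$
It is concentrated in even degrees. It is Noetherian, being generated by $x$
and $\beta$ over a quotient of $\Z[[\beta x]]$.
\item The theory $\hat h_*=h_*[x^{-1}]$ vanishes on free $G$-spaces, because
$x$ acts as zero on $h_*(G)$.
\end{itemize}

Put $\zeta=1+\beta x$. When $x$ is inverted, $\zeta$ becomes a primitive $p$-th
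root of unity, and
$$\Lambda:=R[x^{-1}]=\Z_p[\zeta][x^{\pm1}],$$
where $\Z_p$ denotes the $p$-adic integers. The image of $R$ in $\Lambda$ is
generated over $\Z_p[\zeta]$ by $x$ and $\beta=(\zeta-1)/x$. For $s\geq p-1$
define a valuation on $\Lambda$ by
$$v_s\Big(\sum_j a_jx^j\Big)=\min_j\,(s\cdot\ord_pa_j+j).$$
Since $v_s(\beta)=s/(p-1)-1\geq0$, it is nonnegative on the image of $R$. The
Euler class of a nontrivial character $\chi^j$ is
$x(1+\zeta+\dots+\zeta^{j-1})$, and has valuation $1$. In ordinary cohomology
$p$ would vanish in $\Lambda$, and there would be no parameter $s$.

Let $G$ act trivially on $Y$, and let $U\subset Y\times(W\setminus0)$ be open
and invariant. As $U$ is free, the zero section induces an isomorphism
$\hat h_*(Y)\cong\hat h_*(Y\times W,U)$. We obtain a natural map
\begin{equation}\label{localization}
h_*(Y\times W,U)\longrightarrow\hat h_*(Y),
\end{equation}
whose kernel is the $x$-power torsion. For a cone $U$, take $Y$ to be a point
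and let $L(U)\subset\Lambda$ be the image of this map. It contains $1$ and lies
in $e(W)^{-1}R$. Define
$$\iota_s(U)=-\inf v_s(L(U)).$$
If $U\leq U'$ then $L(U)\subset L(U')$. The cross product gives
$L(U)L(U')\subset L(U*U')$, and the Thom isomorphism gives
$L(U*\Sp_1)=x^{-1}L(U)$. Hence $\iota_s$ is an index.

\section{Proof of Theorem \ref{formula}}

Let $\chi$ be the character by which $G$ acts on $E$, and write $v=v_s$ and
$\iota=\iota_s$. The function $\lambda$ is a maximum of Hermitian forms. We
use this to compare its generating functions with families of linear ones.
Loops give a lower bound for the index in Step 1. Steps 2 and 3 show that
arbitrary paths give nothing better, up to a bounded error. Step 4 selects the
additive index.

\subsection{Step 1}

The group $K=U(r)\times U(1)\subset U(r+1)$ acts on $V$ by
$(g,u)(A,z')=u\,(gA,z')$, and commutes with $\Gamma$. Let $\mathfrak k$ be the
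space of block diagonal Hermitian matrices $\xi=(\xi',\xi'')$, and let
$\one\in\mathfrak k$ be the unit matrix. Each $\xi$ acts on $V$ as a Hermitian
operator. Fix positive integers $a,b$, and define the \textit{weight} by
$$\wt\xi=a\tr\xi'+b\,\xi'',\qquad \kappa=\wt\one .$$
Then
\begin{equation}\label{Hab}
H_{a,b}(z):=\max\Big(\frac{\lambda(z)}a,\frac{|z|^2}b\Big)
=\max\{\langle\xi z,z\rangle:\ \xi\geq0,\ \wt\xi\leq1\}.
\end{equation}

A \textit{letter} is a matrix $\xi\in\mathfrak k$ with $0\leq\xi\leq\one/5$.
Its norm on $V$ is at most $2/5$, so $f_\xi\geq0$ is defined. A \textit{word}
$\ww=(\xi_1,\dots,\xi_N)$ is a sequence of letters of odd length, and its
weight is the sum of their weights. It determines the tuple $(f_{\xi_j})$. It
also determines a broken geodesic in $K$, parametrized proportionally to
weight, from $1$ to the \textit{endpoint}
$e^{2\pi i\xi_N}\cdots e^{2\pi i\xi_1}$. A word is \textit{closed} if its
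endpoint is $1$. For $0\leq\xi\leq\one$ we denote by $[\xi]$ the word of five
letters $\xi/5$.

For a continuous family $\ww(y)$, $y\in Y$, of words of length $N$, put
$$\cM(Y)=h_*\big(Y\times V^N,\ \{(y,w):F_{\ww(y)}(w)>0\}\big).$$
Let $\loc:\cM(Y)\to\hat h_*(Y)$ be the map \eqref{localization} multiplied by
$e(V)^{(N-1)/2}$. Adding a nondegenerate Hermitian form in new variables
induces a Thom isomorphism of these relative groups, by \eqref{join}. It is
canonical, since the invariant maximal positive subspaces form a contractible
set. We identify a word with the word obtained by placing two zeros in front.
This changes neither $\cM$ nor $\loc$, and for families of unbounded length we
take direct limits. We have the following properties.

\begin{itemize}
\item[(M1)] $\cM$ and $\loc$ are natural in $Y$, and there are compatible
Mayer--Vietoris sequences for open covers of $Y$.
\item[(M2)] Let $\dd(y)$ be a second family. There is a natural map from the
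group $\cM(Y)$ of $\ww$ to that of $\ww\sharp\dd$. It commutes with $\loc$,
with the Mayer--Vietoris boundary, and with placing zeros in front. To define
it, append zeros and then raise them to the letters of $\dd$. The second
operation enlarges the set $\{F>0\}$.
\item[(M3)] For a family of closed words the nullity of $F$ is constant, so the
positive spaces form a bundle $W^+$. The Thom isomorphism gives
$\cM(Y)\cong h_*(Y)$, and $\loc$ becomes the cap product with
$e(V)^{(N-1)/2}e(W^+)^{-1}$. In particular, homotopic maps into a family of
closed words have the same image in $\cM$.
\item[(M4)] Let $\ww'(y')$, $y'\in Y'$, be closed. Lemma \ref{linear}(a) gives
a product $\cM(Y)\otimes\cM(Y')\to\cM(Y\times Y')$ for the family
$\ww\sharp\ww'$, which $\loc$ takes to the cross product. If $\ww$ is closed
too, it is the cross product in $h_*$.
\end{itemize}

The based loop group $\Omega K$ has a commutative Pontryagin ring
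$\hat h_*(\Omega K)$, with augmentation
$\varepsilon:\hat h_*(\Omega K)\to\Lambda$. Consider the closed words
$[(P,0)]$, where $P\in\C P^{r-1}$ is a projection of rank one. Let $y$ be the
Euler class of the tautological bundle, and take the basis of
$h_*(\C P^{r-1})\cong\cM(\C P^{r-1})$ dual to $1,y,\dots,y^{r-1}$. Applying
$\loc$ and mapping to $\Omega K$, we get classes
$\fb_0,\dots,\fb_{r-1}\in\hat h_*(\Omega K)$, to which we assign weight $a$. In
the same way the single word $[(0,1)]$ gives a class $\fb_r$ of weight $b$.

The image of $(P,0)$ in $V$ is the tautological line tensored with $E$. Its
Euler class is $(x+y+\beta xy)^d=(x+\zeta y)^d$. By Lemma \ref{linear}(b) and
(M3),
$$\varepsilon(\fb_j)=(-\zeta)^j\binom{d+j-1}{j}x^{-d-j}\quad(j<r),\qquad
\varepsilon(\fb_r)=e(V)^{-1}.$$
Therefore
\begin{equation}\label{values}
\min_{j<r}v(\varepsilon(\fb_j))=-c,\qquad v(\varepsilon(\fb_r))=-n .
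\end{equation}

\begin{lemma}\label{lower}
If $H$ is autonomous and $H>\lambda$ on $M$, then $\iota(\phi_H^k)\geq kc$ for
all $k\geq1$.
\end{lemma}

\begin{proof}
For large odd $N$, the elementary generating function $f$ of $\phi_{H/N}$
satisfies $f\geq\tan(\pi/N)\lambda\geq f_{(P,0)/N}$ for all $P$. Represent
$\phi_H^k$ by the $k$-fold $\sharp$-product $\ff$ of the tuple $(f,\dots,f)$ of
length $N$. Replacing $f$ by $f_{(P_l,0)/N}$ in the $l$-th factor, we get a
family of closed words over $Y=(\C P^{r-1})^k$ whose functions are at most
$F_\ff$. So the projection along $Y$ maps $\cM(Y)$ to $h_*(V^{N'},U(\ff))$,
where $N'$ is the length of $\ff$. By Lemma \ref{linear}(b) and (M4), we get
$\varepsilon(\fb_j)^k\in e(V)^{(N'-1)/2}L(U(\ff))$ for every $j<r$. Now apply
\eqref{values}.
\end{proof}

\subsection{Step 2}

Let $\Omega_k$ be the space of closed words of weight at most $k$. Let
$\cB_k\subset\hat h_*(\Omega K)$ be the $R$-span of the monomials in
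$\fb_0,\dots,\fb_r$ of weight at most $k$. Let $\mathfrak c$ be the class
obtained from the single word $[\one]$ in the same way as $\fb_r$.

\begin{lemma}\label{loops}
Let $\ww:Y\to\Omega_k$ be a family of bounded length. Then $\ww\sharp[\one]$
factors, up to homotopy in $\Omega_{k+\kappa}$, through a family
$X\to\Omega_{k+\kappa}$ with the following properties.

(a) $h_*(X)\to h_*(\Omega K)$ is a split injection of free $R$-modules.

(b) The image of $\loc\cM(X)$ in $\hat h_*(\Omega K)$ lies in
$\cB_k\mathfrak c$.
\end{lemma}

\begin{proof}
For odd $N\geq3$ consider the manifold
$$\mathcal X=\{(u_1,\dots,u_N)\in K^N:\ u_N\cdots u_1=1,\
\det(1-u_j)\neq0\}.$$
Write $u_j=e^{2\pi i\xi_j}$ with $0<\xi_j<\one$. Then
$([\xi_1],\dots,[\xi_N])$ is a family of closed words over $\mathcal X$. A
closed word $\ww=(\xi_j)$ of length $N$ gives the point
$\alpha(\ww)=(\xi_j+\one/N)_j$ of $\mathcal X$.

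The word over $\alpha(\ww)$ is homotopic to $\ww\sharp[\one]$, continuously in
$\ww$, through closed words of constant weight. Indeed, the deformation
$(t\xi,(1-t)\xi)$ lets us move zeros and split letters. So we can deform
$\ww\sharp[\one]$ to $([\xi_1],\dots,[\xi_N],[\one],0)$. Since $\one$ is
central, we can then transfer it linearly to the first $N$ blocks. Finally we
move the zeros to the front.

\textit{The topology of $\mathcal X$.} The function
$$\mathcal E=-\sum_j\log|\det(1-u_j)|=-\sum_j\tr\log(2\sin\pi\xi_j)$$
is proper and bounded below. Use the partial products $u_j\cdots u_1$, $j<N$,
as coordinates. If the $j$-th of them is multiplied on the left by
$e^{2\pi it\eta}$, the derivative of $\mathcal E$ is
$$-\pi\tr\big(\eta\,(\cot\pi\xi_j-\cot\pi\xi_{j+1})\big).$$
The map $\xi\mapsto\cot\pi\xi$ is a diffeomorphism onto $\mathfrak k$. So the
critical points are the points $(u,\dots,u)$ of $\mathcal X$; they satisfy
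$u^N=1$. For the same reason, the kernel of the Hessian consists of the vectors
$(\dot u,\dots,\dot u)$ with $\dot u$ in the kernel of the differential of
$u\mapsto u^N$. That kernel is the tangent space of the conjugacy class of
$u$. Thus $\mathcal E$ is Morse--Bott, and its critical manifolds are complex
flag manifolds.

A maximal torus $\mathbb T\ni u$ acts by conjugation and preserves the Hessian.
On its fixed set $\mathcal X\cap\mathbb T^N$ the Hessian is positive, because
$-\log\sin$ has positive second derivative. So the negative space is a real
representation of $\mathbb T$ without fixed vectors, and has even dimension.
Hence $\mathcal X$ has the homotopy type of a finite complex with cells of even
dimension only.

The integers $\sum\tr\xi'_j$ and $\sum\xi''_j$ are locally constant. Let
$X_{l,m}$ be the part where they equal $l+r$ and $m+1$. At a critical point the
eigenvalues of $N\xi$ are positive integers. So $X_{l,m}$ is empty unless
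$l,m\geq0$. A conjugacy class contributes one cell for each ordering of the
eigenvalues of $N\xi'$. Hence the number of cells of $X_{l,m}$ is at most the
number $\binom{l+r-1}{r-1}$ of $r$-tuples of positive integers with sum $l+r$.

\textit{Comparison with $\Omega K$.} Let $X$ be the union of the $X_{l,m}$ with
$al+bm\leq k$. For these $l,m$, let $B_{l,m}=(\C P^{r-1})^l$ parametrize the
$\sharp$-products of $l$ words $[(P,0)]$ and $m$ words $[(0,1)]$. Take $N$ at
least as large as the lengths of these words and of the words $\ww(y)$. Then
$\alpha$ maps $Y$ to $X$, and $B_{l,m}$ to $X_{l,m}$.

By Bott's theorem \cite{Bo}, $H_*(\Omega U(r);\Z)$ is the symmetric algebra on
$H_*(\C P^{r-1};\Z)$ with the class of a point inverted. So the image of
$H_*(B_{l,m})$ in $H_*(\Omega K)$ is a direct summand of rank
$\binom{l+r-1}{r-1}$. The group $H_*(X_{l,m})$ is free of at most this rank. It
therefore maps isomorphically onto the summand, and
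$H_*(B_{l,m})\to H_*(X_{l,m})$ is onto.

All these spaces have free homology in even degrees, so their
Atiyah--Hirzebruch spectral sequences for $h_*$ degenerate. This gives (a), and
shows that $h_*(B_{l,m})\to h_*(X_{l,m})$ is onto. Then (b) follows from (M3),
(M4) and the K\"unneth formula.
\end{proof}

\subsection{Step 3}

A path in $K$ can be closed up at a bounded cost in weight. However, this can
be done continuously only for endpoints in a small open set. We now show that
patching these local closings also has a bounded cost.

Let $S\subset K$ be open. Denote by $\cM_k(S)$ the group $\cM$ of the space of
words of weight at most $k$ with endpoint in $S$. Denote by $T(S)$ the group
$\hat h_*$ of the space of all paths in $K$ from $1$ to $S$. It is a module
over $\hat h_*(\Omega K)$, and its Mayer--Vietoris sequences are linear over
this ring. We write $\loc$ also for the induced map $\cM_k(S)\to T(S)$, and
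$L_k(S)$ for its image. By (M4),
\begin{equation}\label{module}
\cB_j\,L_k(S)\subset L_{j+k}(S).
\end{equation}

The ring $\cB=\bigoplus_{k\geq0}\cB_k$ is a finitely generated commutative
$R$-algebra, so it is Noetherian. Call a sequence of subsets $J_k\subset T(S)$
\textit{tame} if there are $k_0$ and $g_1,\dots,g_m\in T(S)$ such that
$$J_k\subset\cB_{k+k_0}g_1+\dots+\cB_{k+k_0}g_m\qquad\text{for all }k.$$
Tameness is preserved by finite sums, by bounded shifts of $k$, by enlarging
$S$, and by multiplication by a fixed element of $\hat h_*(\Omega K)$.

\begin{proposition}\label{tame}
The sequence $L_k(K)$ is tame.
\end{proposition}

\begin{proof}
Near any point of $K$ the matrix $g^{-1}$ has the form $e^{2\pi i\eta(g)}$,
with $\eta$ continuous and $0\leq\eta\leq2\cdot\one$. Cover $K$ by finitely
many small convex open balls. For each ball $O$ of the cover, a cutoff gives a
continuous map $\eta:K\to\mathfrak k$ with $0\leq\eta\leq2\cdot\one$ and with
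$e^{2\pi i\eta(g)}=g^{-1}$ on $O$. Put
$$\dd(g)=[\eta(g)/2]\sharp[\eta(g)/2],\qquad
\dd'(g)=[\one-\eta(g)/2]\sharp[\one-\eta(g)/2].$$
To a word with endpoint $g$ append $\dd(g)$, then $[\one]$, then $\dd'(g)$.
This does not change the endpoint. By (M2) we get, for every open $S\subset K$,
a map
$$D:\cM_k(S)\longrightarrow\cM_{k+5\kappa}(S)$$
which commutes with the Mayer--Vietoris boundary $\partial$. The appended
letters commute and their sum is $3\cdot\one$. Hence
$\loc\circ D=\theta^3\loc$, where $\theta\in\hat h_0(\Omega K)$ is the class of
the loop $e^{2\pi it\one}$. Note that $\theta$ and $x$ are invertible.

\medskip
\noindent\textbf{Claim.} \textit{Let $S\subset O$ be open, with the homotopy
type of a finite complex. Then $L_k(S)$ is tame. Moreover, there is an integer
$C$, independent of $k$, such that $x^CDu=0$ whenever $u\in\cM_k(S)$ and
$\loc u=0$.}

\medskip
Over $S$, appending $\dd(g)$ closes the word. So $D$ factors as
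$$\cM_k(S)\longrightarrow\cM(S\times\Omega_{k+3\kappa})
\stackrel{D'}{\longrightarrow}\cM_{k+5\kappa}(S).$$
Here the first map records the endpoint $g$ and appends $\dd(g)$ and $[\one]$,
and $D'$ appends $\dd'(g)$. A class $u\in\cM_k(S)$ comes from words of bounded
length. By Lemma \ref{loops}, with $k+2\kappa$ in place of $k$, and by (M3), its
image in the middle group comes from a class
$$u'\in\cM(S\times X)\cong h_*(S)\otimes_Rh_*(X).$$
Appending the path $\dd'(g)$ is a homotopy equivalence from $S\times\Omega K$
to the space of paths from $1$ to $S$. It identifies the module $T(S)$ with
$\hat h_*(S)\otimes_\Lambda\hat h_*(\Omega K)$, and $\theta^3\loc u$ with the
image of $\loc u'$.

The $R$-module $h_*(S)$ is finitely generated. So Lemma \ref{loops}(b) shows
that $\theta^3L_k(S)$ is tame, and hence so is $L_k(S)$. If $\loc u=0$, then
$\loc u'=0$ by Lemma \ref{loops}(a), so $u'$ is $x$-power torsion. Since $R$ is
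Noetherian, some $x^C$ kills all $x$-power torsion in $h_*(S)$. Since $h_*(X)$
is free, $x^Cu'=0$. This proves the claim.

\medskip
Now we add the balls one at a time. Let $S$ be a union of some of them, assume
that $L_k(S)$ is tame, and let $O$ be the next ball. The set $S\cap O$ has a
finite cover by convex open sets, so the claim applies to it, as well as to
$O$. By \eqref{module},
$$\bigoplus_k\partial L_k(S\cup O)\ \subset\ \bigoplus_kL_k(S\cap O)$$
is an inclusion of graded $\cB$-modules. By the claim, the larger module lies
in a finitely generated one. Since $\cB$ is Noetherian, the smaller module is
generated by finitely many elements $\partial g_l$, with
$g_l\in L_{k_l}(S\cup O)$.

Let $g\in L_k(S\cup O)$. After subtracting an element of
$\sum_l\cB_{k-k_l}g_l$ we may assume that $\partial g=0$. Write $g=\loc u$
with $u\in\cM_k(S\cup O)$. Then $\loc\partial u=0$, so
$\partial(x^CDu)=0$ by the claim. By exactness, $x^CDu$ comes from
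$\cM_{k+5\kappa}(S)\oplus\cM_{k+5\kappa}(O)$. Thus $g$ lies in the image of
$$x^{-C}\theta^{-3}\big(L_{k+5\kappa}(S)\oplus L_{k+5\kappa}(O)\big).$$
Hence $L_k(S\cup O)$ is tame, and the induction is complete.
\end{proof}

\begin{corollary}\label{upper}
There is a constant $C$ such that, for autonomous $H$ with $H<H_{a,b}$ on $M$,
$$\iota(\phi_H^k)\leq k\max(c/a,\,n/b)+C\qquad\text{for all }k\geq1.$$
\end{corollary}

\begin{proof}
The space of all paths is contractible. So $T(K)=\Lambda$, and
$\hat h_*(\Omega K)$ acts on it through $\varepsilon$. By Proposition
\ref{tame}, by \eqref{values}, and because $v\geq0$ on $R$, we have
$v\geq-k\max(c/a,n/b)-C$ on $L_k(K)$.

Choose an odd $N\geq5k$ so large that the elementary generating function $f$ of
$\phi_{kH/N}$ satisfies $f<\pi kH_{a,b}/N$ away from $0$. The tuple
$\ff=(f,\dots,f)$ of length $N$ represents $\phi_H^k$. Let $\Delta$ be the
convex set of words of length $N$ whose letters have weight at most $k/N$. By
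\eqref{Hab}, for every unit vector $w\in V^N$ there is $(\xi_j)\in\Delta$ with
$$\sum_jf(w_j)<\pi\sum_j\langle\xi_jw_j,w_j\rangle .$$
This condition is open and $G$-invariant in $w$, and convex in $(\xi_j)$. A
partition of unity gives a continuous invariant map $\ww:V^N\to\Delta$ which
satisfies it on the unit sphere.

Since $\tan\pi\xi\geq\pi\xi$, the map $w\mapsto(\ww(w),w)$ sends the pair
$(V^N,U(\ff)\cap\{|w|=1\})$ to the pair which defines $\cM(\Delta)$. Therefore
$e(V)^{(N-1)/2}L(U(\ff))\subset L_k(K)$, and the estimate follows.
\end{proof}

\subsection{Step 4}

Let $\mathcal F$ be the algebra of functions on $M$ generated by $1$ and the
traces $\tr(AA^*)^j$. Their homogeneous extensions are functions of the
conjugation invariants of the moment map of $K$, so their flows commute. Hence
for any Maslov quasimorphism $\m$, the map $H\mapsto\m(\phi_H)$ is additive and
monotone on $\mathcal F$, and takes $1$ to $1$. It is thus a positive linear
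functional, and extends to the uniform closure of $\mathcal F$. This closure
contains all continuous functions of $\lambda$. For $\m=\m_\nu$, the functional
on these is given by a probability measure $\rho_\nu$ on the interval
$\lambda(M)$.

Let $\mathcal N$ be the set of additive indices $\nu\geq\iota$. It is compact
in the topology of pointwise convergence. By \eqref{rate}, the number
$\m_\nu(\phi)$ is continuous in $\nu$, so $\rho_\nu$ is weakly continuous in
$\nu$. Approximating $\lambda$ from above in $\mathcal F$, we get from Lemma
\ref{lower} that
\begin{equation}\label{mean}
\int t\,d\rho_\nu(t)\geq c/n\qquad\text{for all }\nu\in\mathcal N .
\end{equation}

Now let $H\in\mathcal F$ with $H<H_{a,b}$, and let $\ff$ be a tuple of length
$N$ which represents $\phi_H^k$. Iterating the first inequality in
\eqref{sandwich} gives
$$\iota(U(\ff)^{*l})-l\,n(N-1)/2\ \leq\ \iota(\phi_H^{kl})+n(l-1).$$
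Divide by $l$, let $l\to\infty$, and use Corollary \ref{upper}. Then Lemma
\ref{HB}, applied to $U_0=U(\ff)$, provides $\nu\in\mathcal N$ with
$\nu(\phi_H^k)\leq k\max(c/a,n/b)+n$. By \eqref{rate},
$$\m_\nu(\phi_H)\leq\max\Big(\frac c{na},\frac1b\Big)+\frac1k .$$
Let $k\to\infty$ and $H\to H_{a,b}$, and multiply by $a$. We get
$$\inf_{\nu\in\mathcal N}\int\max(t,a/b)\,d\rho_\nu(t)\ \leq\ \max(c/n,\,a/b).$$
The set $\mathcal N$ does not depend on $a$ and $b$, so we can let
$a/b\to c/n$. By compactness, some $\nu\in\mathcal N$ satisfies
$\int\max(t,c/n)\,d\rho_\nu\leq c/n$. This measure is supported in
$\{t\leq c/n\}$. By \eqref{mean} it is the Dirac measure at $c/n$.

Finally let $H$ be any contact Hamiltonian, and let $C$ exceed its maximum on
$[0,1]\times\Sigma_c$. There is a continuous function $g$ with $g(c/n)=C$ and
$H<g\circ\lambda$. Approximating $g\circ\lambda$ in $\mathcal F$ and using
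monotonicity, we obtain $\m_\nu(\phi_H)\leq C$. The lower bound in
\eqref{heavy} is proved in the same way. \qed

\section{Proof of Theorem \ref{C0} and Corollary \ref{consequences}}

\subsection{Proof of Theorem \ref{C0}}

\begin{lemma}\label{small}
Let $\phi\in\tC$ satisfy $\langle\Phi z,z\rangle>0$ for all $z\neq0$. Then
$|\nu(\phi)-\nu'(\phi)|\leq n+1$ for any additive indices $\nu,\nu'$.
\end{lemma}

\begin{proof}
Let $\ff$ represent $\phi$, so that $\ff'=(-f_N,\dots,-f_1)$ represents
$\phi^{-1}$. Write their functions as $F(q,y)$ and $F'(q',y')$, with
$y,y'\in V^{N-1}$. By \eqref{fiber}, at a point where $\nabla_yF=0$ we have
$4|q|^2-|\nabla_qF|^2=4\langle\Phi z,z\rangle$. So $|\nabla_qF|<2|q|$ there,
unless $(q,y)=0$. The same holds for $F'$. It follows that none of the
functions
$$J_t=F(tq,y)+F'(tq',y')+Q(q,q'),\qquad t\in[0,1],$$
has a nonzero critical point. Indeed, at a critical point $|q'|\leq t^2|q|$ and
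$|q|\leq t^2|q'|$, and each inequality is strict if its right hand side is
nonzero. So $q=q'=0$, and then $y=y'=0$.

By \eqref{sharp}, $J_1$ is the restriction of $F_{\ff\sharp\ff'}$ to the kernel
of its map $q$. Shrinking $\ff$ to the zero tuple, we deform $\ff\sharp\ff'$ to
the zero tuple through tuples whose product is the identity. By \eqref{fiber}
the restricted functions have no nonzero critical points. In both deformations
zero stays a regular value on the unit sphere, so the homotopy type of the
positive set does not change.

Put $U_0=\{F(0,\cdot)>0\}$ and $U_0'=\{F'(0,\cdot)>0\}$. These cones have
finitely generated homology, and we have shown that $U_0*U_0'*\Sp_n$ is
homotopy equivalent to $S^{2nN-1}$. Apply the K\"unneth formula over every
field. It shows that $H_*(V^{N-1},U_0;\Z)$ and $H_*(V^{N-1},U'_0;\Z)$ are each
a single copy of $\Z$, in degrees $m$ and $m'$ with $m+m'=2n(N-1)$.

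Thus $U_0*\Sp_2$ is simply connected and has the homology of $S^{m+3}$. So it
is $(m+2)$-connected, and receives a $G$-map from every free $G$-complex of
dimension at most $m+3$. Hence
$\nu(U(\ff))\geq\nu(U_0)\geq\lfloor m/2\rfloor$, and similarly for $\ff'$. With
$t=\lfloor m/2\rfloor-n(N-1)/2$ we get $\nu(\phi)\geq t$ and
$\nu(\phi^{-1})\geq-t-1$. By \eqref{defect}, $\nu(\phi)+\nu(\phi^{-1})\leq n$.
So $t\leq\nu(\phi)\leq t+n+1$, where $t$ does not depend on $\nu$.
\end{proof}

Put $\delta=\m_\nu-\m_{\nu'}$. Suppose that the image of $\phi$ in $\cC$ is
$C^0$-close to the identity. The map of the sphere induced by $\Phi$ is then
close to some $g\in\Gamma$. Since $\Phi$ commutes with $\Gamma$, the element
$g$ is central. The centralizer of $\Gamma$ in $U(n)$ is connected, so $g$ is
the time-one map of an element $\psi_g\in\tC$, which we fix. Lemma \ref{small}
and \eqref{rate} bound $\delta(\psi_g^{-1}\phi)$, and there are finitely many
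$g$. So $\delta$ is bounded on the preimage of a $C^0$-neighborhood of the
identity of $\cC$.

In particular $\delta$ is bounded on the central subgroup $\pi_1(\cC)$. Being
homogeneous, it vanishes there, and so it descends to $\cC$. We now use two
general facts \cite[Section 1]{EPP}. A homogeneous quasimorphism on a
topological group is continuous if it is bounded near the identity (this is
due to Shtern). A continuous homogeneous quasimorphism on a dense subgroup
extends to one on the whole group. The theorem follows. \qed

\subsection{Proof of Corollary \ref{consequences}}

For $c\in[d,d+1]$ let $\m_c$ be a quasimorphism given by Theorem \ref{formula}.

(a) The differences $\m_c-\m_d$, $c\neq d$, are linearly independent, and
Theorem \ref{C0} applies to them. A homogeneous quasimorphism is bounded on
commutators, so a group with a nonzero one is not uniformly perfect.
Commutator length is defined on all of $\cC$, because $\cC$ is perfect
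\cite{R}.

(b) For positive autonomous Hamiltonians $H,H'$, monotonicity gives
$$\m_c(\phi_{H'})/\m_c(\phi_H)\ \leq\ \gamma(\phi_H,\phi_{H'})\ \leq\
\max_M H'/H .$$
Extend a continuous function $g$ on $[d,d+1]$ by constants to $\R$, and
approximate $e^{g(n\lambda)}$ uniformly by smooth Hamiltonians. By the right
inequality they form a Cauchy sequence in $Z(M)$. By both inequalities and
\eqref{heavy}, the limits for $g$ and $g'$ are at distance $\max|g-g'|$. So the
completion contains $C[d,d+1]$ isometrically. By the Banach--Mazur theorem this
space contains every separable metric space.

(c) For some $c$, the linear functionals defined by $\m$ and $\m_c$ on
$\mathcal F$ are different. They agree on constants. So some $H\in\mathcal F$
satisfies $\m(\phi_H)>0>\m_c(\phi_H)$. As $\m_c$ is monotone, no positive power
of $\phi_H$ is generated by a nonnegative Hamiltonian.

(d) If $\Sigma_c$ were displaceable, there would be a function $H$ with
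displaceable support and with $H=1$ on $\Sigma_c$. Then $\m_c(\phi_H)=1$ by
\eqref{heavy}, which contradicts the vanishing property. \qed

\end{document}
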